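\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Ker}{\mathsf{Ker}}
\DeclareMathOperator{\Cok}{\mathsf{Cok}}
\DeclareMathOperator{\Mod}{\mathsf{Mod}}
\DeclareMathOperator{\modcat}{\mathsf{mod}}
\DeclareMathOperator{\perf}{\mathsf{perf}}
\DeclareMathOperator{\Supp}{\mathsf{Supp}}
\DeclareMathOperator{\Pic}{\mathsf{Pic}}
\DeclareMathOperator{\rk}{\mathsf{rk}}
\newcommand{\Db}{\mathsf D^{\mathsf b}}
\newcommand{\catT}{\mathsf T}
\newcommand{\catC}{\mathsf C}
\newcommand{\catG}{\mathsf G}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathbb L}
\newcommand{\RR}{\mathbb R}
\newcommand{\pr}{\mathrm{pr}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
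\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{introthm}{Theorem~\ref{thm main}}
\newtheorem*{introcor}{Corollary~\ref{cor manifolds}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{observation}[equation]{Observation}
\newtheorem{construction}[equation]{Construction}

\begin{document}

\title{Partial Serre duality and algebraicity of complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18G80; 14F08; 32J10; 32C35.}
\keywords{Saturated category, Partial Serre functor, Moishezon space, Algebraic reduction, Strong generator.}

\begin{abstract}
The derived category of a smooth proper variety is saturated: its cohomological functors of finite type are representable. Bondal and Van den Bergh found that this fails for compact complex surfaces without curves. We show that it fails for every compact complex manifold which is not algebraic. Previously, To\"en and Vaqui\'e had deduced algebraicity from the stronger assumption that the dg enhancement is smooth and proper.

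More generally, a compact complex space is Moishezon if and only if each cohomological functor of finite type on its perfect complexes is represented by a bounded coherent complex. The proof uses partial Serre duality to form cones of natural transformations, and produces functors whose supports cannot be those of coherent complexes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Representability theorems are a basic source of objects in triangulated categories. On the bounded derived category of a smooth projective variety, for instance, each cohomological functor of finite type is representable. Categories with this property are called \emph{saturated}, following Bondal--Kapranov \cite{BK}. Bondal--Van den Bergh \cite{BV} traced the property back to the existence of a strong generator.

The definition makes equally good sense for a compact complex manifold $X$, whose bounded coherent derived category $\Db(X)$ always has finite dimensional morphism spaces. However, it was shown in \cite{BV} that $\Db(X)$ is not saturated if $X$ is a surface without curves. This example suggests that saturatedness singles out the algebraic manifolds.

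To be precise, a compact complex space is \emph{Moishezon} if each reduced irreducible component has as many algebraically independent meromorphic functions as its dimension. By Artin \cite{Art}, these are the analytifications of the proper algebraic spaces over $\CC$.

\begin{question}
Let $X$ be a compact complex manifold such that the triangulated category $\Db(X)$ is saturated. Is $X$ Moishezon?
\end{question}

The strongest earlier result known to us is due to To\"en--Vaqui\'e \cite{TV}. They proved that $X$ is Moishezon if the dg enhancement of $\Db(X)$ is Morita equivalent to a smooth and proper dg algebra, by mapping $X$ to the algebraic moduli stack of objects in that category. Their hypothesis implies the existence of a strong generator, and hence saturatedness. The hypothesis of the question, on the other hand, does not visibly provide a generator of any kind.

We answer the question affirmatively, and allow arbitrary singularities.

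\begin{introthm}
A compact complex space $X$ is Moishezon if and only if each cohomological functor of finite type on $\perf X$ is represented by an object of $\Db(X)$.
\end{introthm}

\begin{introcor}
For a compact complex manifold $X$, the following are equivalent: $X$ is Moishezon; $\Db(X)$ has a strong generator; $\Db(X)$ is saturated. If $X$ is K\"ahler, then these conditions hold if and only if $X$ is projective.
\end{introcor}

Representability on Moishezon spaces is essentially known, so our task is to find a non-representable functor on each of the other spaces. We choose a non-Moishezon subvariety of minimal dimension, and consider its algebraic reduction $f\colon W\to Y$. The argument has three parts.

\subsection*{I. Cones of natural transformations}
Oppermann--Psaroudakis--Stai \cite{OPS} study \emph{partial Serre functors}, given by $\catT(E,-)^\ast\cong\catT(-,\mathbb SE)$ for $E$ in a subcategory of $\catT$. The idea we take from their work is to let the objects $\mathbb SE$ leave the subcategory, and to build representing objects out of their products. In this way any natural transformation between homological functors on $\perf X$ acquires a cone after dualizing (Theorem~\ref{thm cone}); in the language of pure-injective objects this goes back to Krause \cite{Kra}. If the kernel and cokernel are finite dimensional, then the cone is of finite type, however large the two functors are.

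\subsection*{II. Small algebraic dimension}
A functor on $\perf X$ has a support, which is an analytic set whenever the functor is representable. If $Y$ is a point, then we obtain a non-zero functor with empty support (Proposition~\ref{prop zero}), extending the example of \cite{BV}. If $Y$ is a curve, then local sections of $f$ need not glue, but their pull-back functors do. The result is a functor supported on a discontinuous section (Theorem~\ref{thm one}).

\subsection*{III. Large algebraic dimension}
If $\dim Y\ge2$, then we show that each perfect complex is orthogonal to a general topologically trivial line bundle on a general fibre of $f$. This gives a functor supported on infinitely many fibres (Theorem~\ref{thm two}). For K\"ahler manifolds, fibrations with algebraic fibres were analysed by Campana \cite{Cam} and Fujiki \cite{Fuj}, using compactness of cycle spaces. That compactness is not available here, and we replace it by an extension argument for one particular divisor.

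\subsection*{Conventions}
Functors are $\CC$-linear, and $(-)^\ast=\Hom_\CC(-,\CC)$. Homological functors are covariant and cohomological functors are contravariant. Such a functor $H$ with values in vector spaces is \emph{of finite type} if $\bigoplus_jH(E[j])$ is finite dimensional for each $E$. Inside the derived category of $\OO_X$-modules, $\Db(X)$ consists of the complexes with bounded coherent cohomology, and $\perf X$ of those which are locally bounded complexes of finite free modules. Analytic subsets are closed, and $\MM$ denotes meromorphic functions. We freely use resolution of singularities, GAGA, generic flatness, and Grauert's theorems on direct images.

\section{Functors of finite type}

\subsection*{Fredholm transformations}
Let $\catT$ be a compactly generated triangulated category, and let $\catC$ be a full triangulated subcategory consisting of compact objects. By Brown representability there is a partial Serre functor $\mathbb S\colon\catC\to\catT$, that is,
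\[\catT(E,T)^\ast\cong\catT(T,\mathbb SE)\]
naturally in $E\in\catC$ and $T\in\catT$; see \cite[Corollary~3.6]{OPS} or \cite[Corollary~4.23]{Rou}.

\begin{definition}
A natural transformation $\alpha\colon A\to B$ of homological functors $\catC\to\Mod\CC$ is \emph{Fredholm} if $\bigoplus_j(\Ker\alpha_{E[j]}\oplus\Cok\alpha_{E[j]})$ is finite dimensional for each $E\in\catC$.
\end{definition}

\begin{theorem}\label{thm cone}
Let $\alpha\colon A\to B$ be a natural transformation of homological functors $\catC\to\Mod\CC$.
\begin{enumerate}
\item There is an object $I_A\in\catT$ with $\catT(-,I_A)|_\catC\cong A^\ast$.
\item There is a cohomological functor $H_\alpha$ on $\catC$ with exact sequences
\[0\to(\Ker\alpha_E)^\ast\to H_\alpha(E)\to(\Cok\alpha_{E[-1]})^\ast\to0.\]
In particular, if $\alpha$ is Fredholm then $H_\alpha$ is of finite type.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Mod\catC$ be the category of functors $\catC^{\mathsf{op}}\to\Mod\CC$, and write $\mathsf yT=\catT(-,T)|_\catC$. For $F\in\Mod\catC$ and $E\in\catC$ we have
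\[\Hom(F,\mathsf y\mathbb SE)\cong\Hom(F,\catC(E,-)^\ast)\cong F(E)^\ast.\]
Hence each $F$ embeds in $\mathsf yI$ for some product $I$ of objects $\mathbb SE$. Taking $F=\mathsf yT$ and using the duality formula, we also see that
\begin{equation}\label{eq full}
\mathsf y\colon\catT(T,I)\to\Hom(\mathsf yT,\mathsf yI)\quad\text{is bijective for each }T\in\catT.
\end{equation}
This holds for $I=\mathbb SE$, and therefore for all summands of products of such objects.

A homological functor is a filtered colimit of representable functors \cite[Lemma~2.7]{Kra}. Thus $\Hom(-,A^\ast)\cong(-\otimes_\catC A)^\ast$ is exact, so $A^\ast$ is injective and hence a summand of some $\mathsf yI$. By \eqref{eq full} the corresponding idempotent comes from an idempotent of $I$, which splits since $\catT$ has coproducts. This gives $I_A$, and similarly $I_B$.

By \eqref{eq full} again, $\alpha^\ast$ is induced by a morphism $I_B\to I_A$. Let $T$ be its cone and put $H_\alpha=\mathsf yT$. Claim (2) follows from the exact sequence
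\[B(E)^\ast\to A(E)^\ast\to H_\alpha(E)\to B(E[-1])^\ast\to A(E[-1])^\ast.\qedhere\]
\end{proof}

If $X$ is a compact complex space, then $\perf X$ is essentially small, and injective resolutions provide it with a dg enhancement. So Theorem~\ref{thm cone} applies to $\catC=\perf X$, with $\catT$ the derived category of this dg category \cite{Kel}. From now on, a functor on $\perf X$ is called \emph{representable} if it is isomorphic to $\Hom(-,C)$ for some $C\in\Db(X)$.

For completeness we derive the algebraic half of the main theorem from the literature.

\begin{proposition}\label{prop algebraic}
If $X$ is Moishezon, then each cohomological functor $H$ of finite type on $\perf X$ is representable.
\end{proposition}

\begin{proof}
By \cite{Art}, $X$ is the analytification of a proper algebraic space $\mathfrak X$. Analytification identifies their bounded coherent derived categories, and their perfect complexes \cite{Hal}. The quasi-coherent derived category $\catT$ of $\mathfrak X$ is compactly generated, with the perfect complexes as compact objects \cite{Sta}. By Theorem~\ref{thm cone}(1), $H\cong(H^\ast)^\ast$ is represented by some $C\in\catT$. Finally, an object $C\in\catT$ has bounded coherent cohomology as soon as $\bigoplus_j\catT(E,C[j])$ is finite dimensional for each perfect $E$; this is \cite[Theorem~1.1.3]{BNP} over a point.
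\end{proof}

\subsection*{Supports}
For each $x\in X$, choose generators of the maximal ideal of $\OO_{X,x}$. Near $x$, their Koszul complex has cohomology only at $x$, so its extension by zero is an object $\kappa_x\in\perf X$. For a cohomological functor $H$ on $\perf X$ we put
\[\Supp H=\{x\in X\mid H(\kappa_x[j])\ne0\text{ for some }j\}.\]

\begin{observation}\label{obs support}
If $H$ is represented by $C\in\Db(X)$, then $\Supp H=\Supp C$ by Nakayama's lemma. So the support of a representable functor is analytic, and it is empty only if the functor is zero.
\end{observation}

\section{Sheaves modulo torsion}

The following notation is in force until the end of Section~\ref{sec fibres}.

\begin{construction}\label{con setup}
Let $X$ be a compact complex space which is not Moishezon. Among its irreducible analytic subsets which are not Moishezon, choose one of minimal dimension $n$, and call it $Z$. Then $n\ge2$, and all proper analytic subsets of $Z$ are Moishezon.

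Take an algebraic reduction of $Z$ \cite[\S3]{Uen}. This consists of a modification $W\to Z$ with $W$ a compact connected manifold, and a holomorphic surjection
\[f\colon W\to Y\]
with connected fibres onto a projective manifold, such that $f^\ast$ identifies $\MM(Y)$ with $K=\MM(W)$. We have $a=\dim Y<n$. Let $g\colon W\to X$ be the induced map, and write $E_W=\LL g^\ast E$ for $E\in\perf X$.
\end{construction}

The next bound is classical.

\begin{lemma}\label{lem sections}
The meromorphic sections of a coherent sheaf $\mathcal E$ on $W$ form a $K$-vector space of dimension at most $\rk\mathcal E$.
\end{lemma}

\begin{proof}
The $\MM$-module $\mathcal E\otimes\MM$ is locally free of rank $\rk\mathcal E$. Choose a maximal family of global sections which is linearly independent over $\MM_w$ at one point $w$, and hence at all points. Any further section is locally a unique linear combination of these. By uniqueness the coefficients glue to elements of $K$.
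\end{proof}

Let $\catG$ be the Serre quotient of the category of coherent sheaves on $W$ by the torsion sheaves. Its morphisms are the meromorphic homomorphisms, since such a homomorphism between torsion-free sheaves is holomorphic on a coherent subsheaf of full rank. So $\catG$ is $K$-linear, and it has finite dimensional morphism spaces by Lemma~\ref{lem sections}. The length of an object is bounded by its rank.

\begin{lemma}\label{lem forms}
For each simple $S\in\catG$ there is an exact $K$-linear functor $h_S\colon\catG\to\modcat K$, such that the following hold.
\begin{enumerate}
\item $h_S(S)=\End(S)$, and $h_S$ vanishes on the other simple objects.
\item Let $L$ be an extension field of $K$, and let $\varphi\colon\catG\to\modcat L$ be exact and $K$-linear. If $\varphi(S)$ is free of rank $m_S$ over $\End(S)\otimes_KL$ for each simple $S$, then
\[\varphi\cong\Big(\bigoplus_Sh_S^{\oplus m_S}\Big)\otimes_KL.\]
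\end{enumerate}
\end{lemma}

\begin{proof}
The ind-completion of $\catG^{\mathsf{op}}$ is a Grothendieck category, so it contains an injective envelope of $S$. Let $h_S$ be the functor represented by this envelope. It is exact and satisfies (1). Its values are finite dimensional by induction on length.

Writing the envelope as the union of its finite length subobjects containing $S$, we get $h_S=\varinjlim\catG(E_j,-)$ for an inverse system of epimorphisms $E_j\to S$. By the Yoneda lemma, the natural transformations $h_S\to\varphi$ are the elements of $\varprojlim\varphi(E_j)$. This limit surjects onto $\varphi(S)$, since cofiltered limits of finite dimensional vector spaces are exact. Lifting a basis of each $\varphi(S)$ over $\End(S)\otimes_KL$, we obtain a transformation from the right hand side of (2) to $\varphi$. It is invertible on simple objects, hence on all objects.
\end{proof}

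\begin{proposition}\label{prop zero}
If $a=0$, then $\perf X$ admits a non-zero cohomological functor of finite type with empty support.
\end{proposition}

\begin{proof}
Here $K=\CC$, and $S=\OO_W$ is simple in $\catG$. The cohomological functor $H(E)=h_S(\mathcal H^0E_W)^\ast$ is of finite type, and $H(\OO_X)\ne0$. The cohomology sheaves of $(\kappa_x)_W$ are supported on $g^{-1}(x)\ne W$, so they vanish in $\catG$.
\end{proof}

\section{Discontinuous sections}

Throughout this section $a=1$. Our goal is the following.

\begin{theorem}\label{thm one}
If $a=1$, then $\perf X$ admits a cohomological functor of finite type whose support is not analytic.
\end{theorem}

Call a holomorphic map $s\colon\Delta\to W$ from an open disc \emph{Zariski dense} if its image lies in no proper analytic subset of $W$. In this case the preimage of each proper analytic subset is discrete in $\Delta$. We need two lemmas on such discs.

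\begin{lemma}\label{lem discs}
There is a finite surjection $\pi\colon Y'\to Y$ of connected smooth projective curves, such that each point of $Y'$ lies in an open disc $\Delta$ admitting a Zariski dense map $s\colon\Delta\to W$ with $fs=\pi$.
\end{lemma}

\begin{proof}
Let $t$ be a coordinate at $y\in Y$. Near a general point of a component of $f^{-1}(y)$ there are coordinates $z_1,\dots,z_n$ with $tf=z_1^{m_y}$. We have $m_y=1$ for all but finitely many $y$. Adjoining a suitable root of a rational function with simple zeros at the exceptional points, we find $\pi$ whose ramification indices over each $y$ are divisible by $m_y$.

At a point over $y$, take a coordinate $u$ with $t\pi=u^e$. After rescaling, the closed unit disc and the closed unit polydisc lie in the respective charts. Choose positive reals $c_2,\dots,c_n$ which are linearly independent over $\mathbb Q$, and for $|u|<1$ put
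\[s(u)=\Big(u^{e/m_y},\ \exp\big(c_2\tfrac{u+1}{u-1}\big),\ \dots,\ \exp\big(c_n\tfrac{u+1}{u-1}\big)\Big).\]
The smallest analytic subset $W_0\subset W$ containing the image is irreducible. Let $u$ tend to $1$ along the curve $\frac{u+1}{u-1}=-1+i\tau$. By Kronecker's theorem, $W_0$ contains the real torus given by $z_1=1$ and $|z_j|=\exp(-c_j)$ for $j\ge2$. It therefore contains an open piece of the hypersurface $z_1=1$. If $W_0\ne W$, then this forces $W_0$ to be a component of a fibre of $f$. But $f$ is not constant on $W_0$.
\end{proof}

For $s$ as in Lemma~\ref{lem discs}, let $\omega_s(\mathcal E)$ be the space of meromorphic sections of $s^\ast\mathcal E$. Coherent sheaves on $W$ are locally free outside a proper analytic subset, and torsion-free coherent sheaves on $\Delta$ are free. It follows that $\omega_s(\mathcal E)$ has dimension $\rk\mathcal E$ over the field $\MM(\Delta)$, and that we get an exact $K$-linear functor $\omega_s\colon\catG\to\modcat\MM(\Delta)$.

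\begin{lemma}\label{lem common form}
There is an exact functor $\omega\colon\catG\to\modcat K$ such that $\omega_s\cong\omega\otimes_K\MM(\Delta)$ for each $s$ as above.
\end{lemma}

\begin{proof}
Let $S\in\catG$ be simple. By Tsen's theorem the division algebra $\End(S)$ is a field, so it is generated over $K$ by one element $b$. Its minimal polynomial $p$ is irreducible and separable. The characteristic polynomial of the meromorphic endomorphism $b$ has coefficients in $\MM(W)=K$ and divides a power of $p$. Hence it equals $p^{m_S}$, where $m_S=\rk S/\deg p$.

Now $\omega_s(b)$ also has characteristic polynomial $p^{m_S}$, and is annihilated by $p$. So $\omega_s(S)$ is free of rank $m_S$ over $\End(S)\otimes_K\MM(\Delta)$. By Lemma~\ref{lem forms} we may take $\omega=\bigoplus_Sh_S^{\oplus m_S}$. On any given object only finitely many summands are non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm one}]
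Choose finitely many maps $s_i\colon\Delta_i\to W$ as in Lemma~\ref{lem discs}, and relatively compact open discs $\Delta_i'\subset\Delta_i$ which cover $Y'$. For $y\in Y'$ let $i(y)$ be the first index with $y\in\Delta'_{i(y)}$, and put
\[\Sigma=\{s_{i(y)}(y)\mid y\in Y'\}\subset W.\]
We imitate the adelic description of the cohomology of a curve. Write $K'=\MM(Y')$, and let $\mathbb A$ be the restricted product of the fields $\MM_y$ with respect to the subrings $\OO_y$, for $y\in Y'$. Consider the following homological functors of $E\in\perf X$:
\[\Phi(E)=\omega(\mathcal H^0E_W)\otimes_KK',\qquad\mathcal H_i(E)=\mathcal H^0(\LL s_i^\ast E_W),\qquad\Lambda_y(E)=\mathcal H_{i(y)}(E)_y.\]

The natural map $s_i^\ast\mathcal H^0E_W\to\mathcal H_i(E)$ is invertible wherever all cohomology sheaves of $E_W$ are locally free, hence outside a discrete subset of $\Delta_i$. So Lemma~\ref{lem common form} naturally identifies $\Phi(E)\otimes_{K'}\MM(\Delta_i)$ with the meromorphic sections of $\mathcal H_i(E)$. Passing to stalks, we get natural maps
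\[\Lambda_y(E)\to\Phi(E)\otimes_{K'}\MM_y,\]
whose kernels have finite length and whose images are $\OO_y$-lattices. Moreover, a basis of $\Phi(E)$ is a holomorphic frame of $\mathcal H_i(E)$ outside a discrete subset of $\Delta_i$, and this subset meets $\Delta_i'$ in finitely many points. Thus, for all but finitely many $y$, the module $\Lambda_y(E)$ maps isomorphically to the $\OO_y$-span of that basis.

Taking differences now defines a natural transformation of homological functors
\[\alpha_E\colon\Phi(E)\oplus\prod_{y\in Y'}\Lambda_y(E)\to\Phi(E)\otimes_{K'}\mathbb A.\]
Up to finite dimensional changes in its source, $\alpha_E$ is a finite sum of copies of the map $K'\oplus\prod\OO_y\to\mathbb A$, whose kernel and cokernel are $H^0(Y',\OO)$ and $H^1(Y',\OO)$. Since $E$ is perfect, source and target vanish on all but finitely many shifts of $E$. So $\alpha$ is Fredholm, and Theorem~\ref{thm cone} gives a functor $H_\alpha$ of finite type.

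For $x\in X$ we have $\Phi(\kappa_x[j])=0$ for all $j$, while $\Lambda_y(\kappa_x[j])\ne0$ for some $j$ precisely if $gs_{i(y)}(y)=x$. Hence $\Supp H_\alpha=g(\Sigma)$. Suppose this set is analytic. Its preimage in $W$ contains $s_1(\Delta_1')$, so it is all of $W$ by Zariski density. Then $Z$ is covered by the images of finitely many holomorphic discs, which is impossible since $n\ge2$.
\end{proof}

\section{Line bundles on the fibres}\label{sec fibres}

It remains to treat the case $a\ge2$, which we assume throughout this section.

\begin{theorem}\label{thm two}
If $a\ge2$, then $\perf X$ admits a cohomological functor of finite type whose support is not analytic.
\end{theorem}

This is where the minimality of $Z$ enters: the fibration $f$ is algebraic over hypersurfaces of $Y$, although it is not algebraic over $Y$.

\subsection*{Restriction to hypersurfaces}
By Hironaka's flattening theorem \cite{Hir}, after modifying $Y$ and $W$ we may assume that $f$ factors as $W\to W'\to Y$, where all fibres of the compact space $W'$ over $Y$ have dimension $n-a$, and $W\to W'$ is invertible over a dense Zariski open set $Y^\circ\subset Y$. Shrinking $Y^\circ$, we assume that $f$ is smooth over $Y^\circ$, and that each fibre $F_y$ with $y\in Y^\circ$ meets the open set on which $W\to Z$ is an isomorphism.

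Each such $F_y$ is bimeromorphic to a proper analytic subset of $Z$. So it is a Moishezon manifold, and in particular its cohomology has a Hodge decomposition \cite[\S9]{Uen}.

By a \emph{hypersurface} we will mean an irreducible hypersurface $D\subset Y$ which meets $Y^\circ$. Note that a proper analytic subset of $Y^\circ$ contains $D\cap Y^\circ$ for only countably many $D$. For each $D$, the closure $W_D$ of $f^{-1}(D\cap Y^\circ)$ is Moishezon, for the same reason as the fibres. By \cite{Moi} we may fix a modification
\[p\colon\widetilde W_D\to W_D\]
with $\widetilde W_D$ a projective manifold. We also fix a smooth dense Zariski open set $D_0\subset D\cap Y^\circ$ over which $\widetilde W_D\to D$ is smooth, with fibres $\widetilde F_y$ mapping bimeromorphically to $F_y$.

\begin{definition}
A \emph{fibrewise line bundle} $N$ is a family of classes $N_y\in\Pic F_y$, for $y\in Y^\circ$, which locally over $Y^\circ$ comes from a line bundle on the total space. It is \emph{algebraic over} a hypersurface $D$ if there are an \'etale map $D'\to D_0$ from an irreducible variety, and an algebraic line bundle on $\widetilde W_D\times_DD'$ which restricts to $p^\ast N_y$ on each fibre.
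\end{definition}

\begin{proposition}\label{prop extension}
Let $N$ be a fibrewise line bundle which is algebraic over all but countably many hypersurfaces. Then $h^0(N_y)\le1$ for some $y\in Y^\circ$.
\end{proposition}

\begin{proof}
Let $k$ be the minimal value of $h^0(N_y)$, and suppose $k\ge2$. Let $J\subset Y^\circ$ be the proper analytic subset where $h^0(N_y)>k$. Let $V^\circ$ be the $k$-fold fibre power of $f^{-1}(Y^\circ)$ over $Y^\circ$, and let $V$ be the normalization of its closure in $(W')^k$. Then $V$ is compact of dimension $d=a+k(n-a)$. The fibres of the projection $\rho\colon V\to Y$ have dimension at most $k(n-a)$, so taking preimages under $\rho$ does not decrease codimension.

\emph{Step 1: A divisor on $V^\circ$.} For $y\notin J$, a basis $e_1,\dots,e_k$ of $H^0(N_y)$ gives a non-zero section $\det(e_i(x_j))$ of $N_y^{\boxtimes k}$ on $F_y^k$. By Grauert's theorem these sections define a divisor on $\rho^{-1}(Y^\circ\setminus J)$. Its closure $R$ in $V^\circ$ is again a divisor. Indeed, over a small polydisc $U\subset Y^\circ$ we can lift $N$ to a line bundle and choose $k$ sections which form a basis on some fibre outside $J$. Then $R$ is obtained from the divisor of their determinant by discarding the components which do not surject onto $U$.

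\emph{Step 2: Let $D$ be a hypersurface over which $N$ is algebraic, with $D\cap Y^\circ\not\subset J$. Then $R\cap\rho^{-1}(D)$ lies in an analytic subset $Q_D\subset V$ of dimension at most $d-2$.}

We have $H^0(p^\ast N_y)=H^0(N_y)$. So after shrinking $D'$ in the Zariski topology, we may assume that its image $D_1$, which is Zariski open in $D$, avoids $J$. The determinant defines an algebraic divisor $R'$ in the $k$-fold fibre power of $\widetilde W_D\times_DD'$ over $D'$. It has dimension $d-2$ and surjects onto $R\cap\rho^{-1}(D_1)$. Take the Zariski closure of the image of $R'$ in the projective variety $(\widetilde W_D)^k$, then its image in $(W')^k$, and then the preimage in $V$. The union of this set with $\rho^{-1}(D\setminus D_1)$ is the required $Q_D$.

\emph{Step 3: The closure of $R$ in $V$ is analytic.} We use the theorem of Thullen--Remmert--Stein \cite{RS}: if an analytic set of pure dimension $d-1$ is given on the complement of an analytic set $B$ of dimension at most $d-1$, then the points where its closure fails to be analytic form a union of $(d-1)$-dimensional components of $B$. So it suffices to find, on each $(d-1)$-dimensional component $\Gamma$ of $V\setminus V^\circ$, a point with a neighbourhood disjoint from $R$.

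The image $\rho(\Gamma)$ has dimension $a-1\ge1$. Choose a rational function $t$ on $Y$ which restricts to a non-constant rational function on $\rho(\Gamma)$. As $V$ is normal, a general point of $\Gamma$ has a polydisc neighbourhood with coordinates $(w_1,\dots,w_{d-1},z)$, in which $V\setminus V^\circ$ is given by $z=0$ and $t\rho-w_1$ is constant. Let $C_m$ be the set of those $w$ for which $R$ does not meet $\{w\}\times\{0<|z|<1/m\}$.

Each slice $w_1=c$ maps into a hypersurface $D$, and different slices give different hypersurfaces. So Step 2 applies for all but countably many $c$, and then $Q_D$ is nowhere dense in the slice. Hence, for $w$ in a dense open subset of $\{w_1=c\}$, the disc over $w$ meets $Q_D$ discretely, which gives $w\in\bigcup_mC_m$. By the Kuratowski--Ulam theorem this union is not meagre, so some $C_m$ is dense in a non-empty open set $\Omega$.

By Hurwitz's theorem, an isolated intersection of $R$ with a punctured disc persists on all nearby discs. Thus the part of $R$ in $\Omega\times\{0<|z|<1/m\}$ is a union of entire punctured discs. These lie over a nowhere dense closed subset of $\Omega$, which we remove. This gives the desired neighbourhood.

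\emph{Step 4: Too many sections.} By Step 3, $R$ extends to a Weil divisor $\overline R$ on $V$. Push the coherent sheaf $\OO_V(\overline R)$ forward along the first projection $V\to W'$, and pull the result back to a coherent sheaf $\mathcal E$ on $W$. Over a small polydisc in $Y^\circ\setminus J$ we have $\OO_V(\overline R)\cong N^{\boxtimes k}$, so there $\mathcal E$ is a sum of $k^{k-1}$ copies of $N$. In particular
\[\rk\mathcal E=k^{k-1}\qquad\text{and}\qquad\rk f_\ast\mathcal E=k^k.\]
Since $Y$ is projective, $f_\ast\mathcal E$ has $k^k$ rational sections which form a basis at a general point. They give $K$-linearly independent meromorphic sections of $\mathcal E$, contradicting Lemma~\ref{lem sections}.
\end{proof}

In order to apply the proposition, we need two facts about Chern classes.

\begin{lemma}\label{lem classes}
Let $\pi\colon M\to Y^\circ$ be a smooth proper map with connected fibres which have Hodge decompositions. Suppose that for each general hyperplane section $D$ of $Y$ we are given a line bundle $L_D$ on $\pi^{-1}(D_0)$. Then there is a global section $\lambda$ of $R^2\pi_\ast\ZZ$ which restricts to $c_1(L_D)$ for uncountably many $D$. Locally over $Y^\circ$, this $\lambda$ is the Chern class of a line bundle.
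\end{lemma}

\begin{proof}
Since $a\ge2$, the Lefschetz theorem for quasi-projective manifolds \cite{GM} says that $\pi_1(D\cap Y^\circ)\to\pi_1(Y^\circ)$ is onto for general $D$. As $D$ is smooth, the same holds for $\pi_1(D_0)$. So each $c_1(L_D)$ extends to a global section of $R^2\pi_\ast\ZZ$. These sections form a countable group, hence some $\lambda$ occurs uncountably often.

The Hodge numbers of the fibres are upper semicontinuous and add up to the Betti numbers, so they are constant. Thus $R^2\pi_\ast\OO$ is a vector bundle whose formation commutes with base change. The image of $\lambda$ in this bundle vanishes on uncountably many hypersurfaces, hence everywhere. Now apply the exponential sequence over a polydisc.
\end{proof}

\begin{observation}\label{obs spreading}
Let $\pi\colon M\to D_0$ be a smooth projective morphism of varieties with connected fibres. Let $\lambda$ be a section of $R^2\pi_\ast\ZZ$ which is a Chern class on each fibre. Then $\lambda$ comes from an algebraic line bundle after some \'etale base change $D'\to D_0$. Indeed, the pairs of effective divisors on a fibre whose difference has class $\lambda$ are parametrized by countably many varieties. One of these dominates $D_0$, and we take an \'etale multisection of it.
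\end{observation}

\subsection*{Generic vanishing}
Let $q$ be the common value of $h^1(\OO_{F_y})$ for $y\in Y^\circ$.

\begin{proposition}\label{prop irregular}
We have $q>0$.
\end{proposition}

\begin{proof}
Suppose $q=0$, so that line bundles on $F_y$ and on $\widetilde F_y$ are determined by their Chern classes. Each $W_D$ carries a meromorphic function which is non-constant on the general fibre. Its polar divisor gives a line bundle $L_D$ on the manifold $f^{-1}(D_0)$, with $h^0\ge2$ on the general fibre.

The class $\lambda$ of Lemma~\ref{lem classes} now determines a fibrewise line bundle $N$. The analytic set where $h^0(N_y)\ge2$ contains uncountably many hypersurfaces, so it is all of $Y^\circ$. By Observation~\ref{obs spreading}, applied to $p^\ast\lambda$, the family $N$ is algebraic over each hypersurface. This contradicts Proposition~\ref{prop extension}.
\end{proof}

The groups $P_y=\Pic^0F_y$ form a family $P=R^1f_\ast\OO/R^1f_\ast\ZZ$ of $q$-dimensional complex tori over $Y^\circ$. We denote by $\widehat P\to Y^\circ$ the family of the dual tori $\Pic^0P_y$.

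Let $U\subset Y^\circ$ be a polydisc over which $f$ has a section. Then there is a Poincar\'e bundle $\mathcal P$ on $W_U\times_UP_U$: exponentiate the tautological class over the total space of $R^1f_\ast\OO$, trivialize along the section, and descend by the seesaw principle. Any two Poincar\'e bundles differ by a line bundle from $P_U$. For $E\in\perf W$, the set
\[S(E)=\{(y,L)\in P\mid H^\ast(F_y,E\otimes^\LL L)\ne0\}\]
is analytic, since over $U$ it is the support of the coherent complex $\RR\pr_{2\ast}(\pr_1^\ast E\otimes\mathcal P)$.

\begin{proposition}\label{prop vanishing}
For each $E\in\perf W$ we have $S(E)\ne P$.
\end{proposition}

\begin{proof}
Suppose $S(E)=P$. We use $E$ to remove the choice of a base point from the Albanese maps of the fibres, and then pull back a polarization.

\emph{Step 1: A map to $\widehat P$.} There is an $i$ such that $\mathcal F=R^i\pr_{2\ast}(\pr_1^\ast E\otimes\mathcal P)$ has rank $r>0$. Since $P$ is connected, the same $i$ and $r$ work for all $U$. Consider the line bundles
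\[\det\mathcal F=(\Lambda^r\mathcal F)^{\vee\vee}\qquad\text{and}\qquad\mathcal Q=\mathcal P^{\otimes r}\otimes\pr_2^\ast(\det\mathcal F)^{-1}.\]
Twisting $\mathcal P$ by a line bundle from $P_U$ twists $\det\mathcal F$ by its $r$-th power, so $\mathcal Q$ is independent of the choice of $\mathcal P$. For $x\in F_y$, let $\mathcal Q_x$ be the restriction of $\mathcal Q$ to $\{x\}\times P_y$. Then
\[\sigma(x)=\mathcal Q_x\otimes(-1)^\ast\mathcal Q_x^{-1}\in\Pic^0P_y\]
defines a holomorphic map $\sigma\colon f^{-1}(Y^\circ)\to\widehat P$ over $Y^\circ$.

If $\mathcal P$ is trivial along a section, then on $F_y$ the map $\sigma$ is a translate of $x\mapsto\mathcal P_x^{\otimes2r}$. The map $x\mapsto\mathcal P_x$ is not constant, by the seesaw principle and Proposition~\ref{prop irregular}. So $\sigma$ is non-constant on each fibre.

\emph{Step 2: For all but countably many $D$, the map $\sigma p$ becomes algebraic after an \'etale base change $D'\to D_0$.} The construction of Step 1 can also be carried out on a single fibre $F_y$. For $y$ outside a proper analytic subset of $U$, the result is $\sigma|_{F_y}$. Indeed, it suffices that all the higher direct images of $\pr_1^\ast E\otimes\mathcal P$ are flat over $U$ along $P_y$, and that the supports of the kernel and the cokernel of $\Lambda^r\mathcal F\to\det\mathcal F$ meet $P_y$ in codimension at least one and two, respectively. As countably many $U$ cover $Y^\circ$, all but countably many $D$ contain a non-empty open set of such points.

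Fix such a $D$. Since $\Pic^0$ is a bimeromorphic invariant, the restrictions of $P$ and $\widehat P$ to $D_0$ are projective abelian schemes, namely the relative $\Pic^0$ of $\widetilde W_D$ and its dual. After an \'etale base change, $\widetilde W_D$ has a section over $D'$, and hence an algebraic Poincar\'e bundle. The derived pull-back of $E$ to $\widetilde W_D$ is algebraic by GAGA. So the construction of Step 1 yields an algebraic morphism
\[\sigma'\colon\widetilde W_D\times_DD'\to\widehat P\times_{Y^\circ}D'.\]
On a general fibre, $\sigma'$ too is given by the construction on that single fibre. The constructions on $\widetilde F_y$ and on $F_y$ correspond under $p$, since $\RR p_\ast\OO_{\widetilde F_y}=\OO_{F_y}$. Thus $\sigma'=\sigma p$ over a non-empty open subset of $D'$, and then everywhere by the identity theorem.

\emph{Step 3: A polarization.} Apply Lemma~\ref{lem classes} to $\widehat P$, with each $L_D$ relatively ample. The resulting class $\lambda$ is of type $(1,1)$ on each fibre, and positive on some. It is non-degenerate everywhere because it is locally constant, so it is positive everywhere.

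Locally over $Y^\circ$, choose a line bundle $\Theta$ on $\widehat P$ of class $\lambda$. On each fibre, $\Theta\otimes(-1)^\ast\Theta$ does not depend on this choice, since $(-1)^\ast$ inverts topologically trivial bundles. Having class $2\lambda$, it is ample and globally generated on each fibre. So
\[N_y=\sigma^\ast(\Theta\otimes(-1)^\ast\Theta)|_{F_y}\]
is a fibrewise line bundle, and $h^0(N_y)\ge2$ for all $y$ because $\sigma|_{F_y}$ is not constant. By Step 2 and Observation~\ref{obs spreading}, $N$ is algebraic over all but countably many hypersurfaces. This contradicts Proposition~\ref{prop extension}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm two}]
Choose coordinates $z_1,\dots,z_l$ centred at a point of $P$, and for large $j$ consider the points
\[\xi_j=(y_j,L_j)=\big(e^{-j},e^{-j^2},\dots,e^{-j^l}\big).\]
For each non-zero holomorphic germ $\phi$ there is a constant $c$ such that $|\phi(\xi_j)|\ge e^{-cj^l}$ for large $j$. This follows by induction on $l$, on writing $\phi=z_l^m(\phi_0+z_l\psi)$ with $\phi_0$ a non-zero germ in the first $l-1$ variables. Hence each proper analytic subset of $P$ contains only finitely many $\xi_j$.

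By Proposition~\ref{prop vanishing}, the cohomological functor
\[H(E)=\Big(\bigoplus_jH^0(F_{y_j},E_W\otimes^\LL L_j)\Big)^\ast\]
on $\perf X$ is therefore of finite type. The projection formula shows that
\[\Supp H=\bigcup_j\Supp\RR g_\ast L_j=\bigcup_jg(F_{y_j}),\]
where the second equality holds since $g$ is generically an embedding on $F_{y_j}$. Each $P_y$ contains only finitely many $\xi_j$, so the $y_j$ take infinitely many values. Thus $\Supp H$ is a countably infinite union of distinct irreducible analytic sets of dimension $n-a$. Such a subset of a compact space is not analytic.
\end{proof}

\section{The algebraicity criterion}

We can now collect the three cases.

\begin{theorem}\label{thm main}
A compact complex space $X$ is Moishezon if and only if each cohomological functor of finite type on $\perf X$ is represented by an object of $\Db(X)$.
\end{theorem}

\begin{proof}
One implication is Proposition~\ref{prop algebraic}. If $X$ is not Moishezon, then let $a$ be as in Construction~\ref{con setup}. According as $a=0$, $a=1$ or $a\ge2$, take the functor of Proposition~\ref{prop zero}, Theorem~\ref{thm one} or Theorem~\ref{thm two}. It is not representable, by Observation~\ref{obs support}.
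\end{proof}

Recall that an object is a \emph{strong generator} if every object can be built from it using finite sums, shifts, summands and a uniformly bounded number of cones. The existence of such an object means that the category has finite dimension in the sense of Rouquier \cite{Rou}.

\begin{corollary}\label{cor manifolds}
For a compact complex manifold $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is Moishezon.
\item $\Db(X)$ has a strong generator.
\item $\Db(X)$ is saturated.
\end{enumerate}
If $X$ is K\"ahler, then these conditions hold if and only if $X$ is projective.
\end{corollary}

\begin{proof}
$(1)\Rightarrow(2)$: Take a modification $p\colon\widetilde X\to X$ with $\widetilde X$ a projective manifold. The category $\Db(\widetilde X)$ has a strong generator by \cite{BV} and GAGA, and $\RR p_\ast$ is essentially surjective because $\RR p_\ast\LL p^\ast\cong\mathsf{id}$.

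$(2)\Rightarrow(3)$: By \cite[Theorem~1.3]{BV}, an idempotent complete triangulated category with a strong generator is saturated, provided that its graded morphism spaces are finite dimensional. This applies to $\Db(X)$.

$(3)\Rightarrow(1)$: This is Theorem~\ref{thm main}, since $\perf X=\Db(X)$.

Finally, a K\"ahler Moishezon manifold is projective \cite{Moi}.
\end{proof}

\end{document}
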